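\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ph}{\overline{\Phi}}

\begin{document}
\title{Exact tails and moments of strongly anomalous deterministic transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the law of the displacement in weakly chaotic systems from the central region out to ballistic distances, with relative error tending to zero. This gives the exact asymptotics of the transport moments at and beyond the phase transition of their spectrum. The results are proved for two kinds of nonlinear intermittent maps and for the Lorentz gas with infinite horizon in continuous time, where all constants are read off from the corridors.
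\end{abstract}

\section{Introduction}

Transport in a spatially periodic dynamical system is commonly classified through the moments of the displacement $X_t$,
\[
\langle |X_t|^q\rangle = t^{\nu(q)+o(1)},
\]
where the average is over initial conditions. Marginal fixed points and open corridors produce long ballistic episodes, and the graph of $\nu$ then has a corner. This is known as strong anomalous diffusion \cite{CMMV}. Artuso and Cristadoro \cite{AC} computed $\nu(q)$ at even $q$ by cycle expansions, for piecewise linear approximations of intermittent maps. By analogy they recovered the spectrum $\max(q/2,q-1)$ proposed in \cite{AHO} for the Lorentz gas with infinite horizon.

The orders of magnitude have since been established rigorously. Gou\"ezel and Melbourne \cite{GM} proved optimal moment bounds for Young towers (see also \cite{DM}). Below the corner the normalized moments converge to those of the limit law \cite{MT,GM}, which for the Lorentz gas is a Gaussian on the scale $\sqrt{t\ln t}$ \cite{Bl,SV,CD}. At and above the corner the limit law does not determine the moments. B\'alint, Chernov and Dolgopyat \cite{BCD} proved that, for billiards with cusps, the second moment is twice that of the limiting Gaussian. The same doubling has been argued heuristically for the Lorentz flow (see \cite{De}). For L\'evy walks, whose flights are independent, the high moments have been computed from a non-normalizable ``infinite density'' \cite{RDHB,FD}. L\'evy walks model the Lorentz gas well \cite{Za}, and \cite{FD} conjectures that the gas itself has such a density.

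Rigorous results on the tails include upper bounds for the Lorentz collision map \cite{MPT} and precise large deviations for heavy-tailed observables of maps \cite{IT,FFMT}. The latter concern the range in which one large term, or one cluster of them, dominates. A description valid on all scales is classical for independent variables \cite{Na,Ro}; see \cite{BB,Zam,CP} for related results on renewal models.

Here we prove such a description for deterministic transport (Theorem~\ref{T1}) and deduce the exact asymptotics of the moments (Theorem~\ref{T2}). For the Lorentz gas in equilibrium we obtain
\[
\langle |X_t|^2\rangle\sim 2c\,t\ln t,\qquad
\langle |X_t|^q\rangle\sim \frac{q\,c}{q-2}\,t^{q-1}\quad (q>2),
\]
with one explicit geometric constant $c$. We also prove the conjectured infinite density in integrated form, locate its crossover with the Gaussian, and find how the amplitudes depend on the initial ensemble. To our knowledge these statements have not been proved before for these systems. The division into ``no large jump'' and ``one large jump'', and the exponential tilting, come from the independent theory \cite{Na}.

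Section 2 sets up the formalism. Section 3 treats trajectories without long ballistic episodes. Section 4 treats the remaining trajectories, proves the two theorems, and applies them to the three systems of \cite{AC}.

\section{Deterministic transport}

We cut trajectories into \emph{excursions}, labelled by the letters of a countable alphabet $\mathcal A$. Let $G$ be the shift on $\mathcal A^{\mathbb Z}$. A function $f$, possibly unbounded, is called \emph{regular} if there are $C$ and $\theta<1$ such that, for every $k\ge0$,
\[
|f(\omega)-f(\omega')|\le C\theta^k\quad\text{whenever }\omega_i=\omega'_i\text{ for }|i|\le k .
\]
Let $m$ be the natural extension of the invariant probability of a full-branch Gibbs--Markov map. Thus the conditional probability of $\omega_0$, given $\omega_1,\omega_2,\dots$, has a regular logarithm. We write $m(f;A)=\int_A f\,dm$, and make four assumptions.

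\begin{itemize}
\item[(H1)] Each $\omega$ has a real path $x_\omega$, with $x_\omega(0)=0$ and Lipschitz constant $V$. Its first excursion has duration $r(\omega)\ge r_{\min}>0$ and displacement $\xi(\omega)$, and $x_\omega(r+t)=\xi+x_{G\omega}(t)$ for $t\ge0$. The functions $r$ and $\xi$ are regular, and $m(\xi)=0$.
\item[(H2)] Each letter has one of finitely many types $j$. With $\bar r=m(r)$, there are $\alpha>1$ and $c_j>0$ such that
\[
m(r>s,\ j(\omega_0)=j)\sim \bar r\,c_j\,s^{-\alpha}.
\]
\item[(H3)] There are velocities $v_j\in[-V,V]$, not all zero, such that $D=\sup_{u\le r}|x_\omega(u)-v_{j(\omega_0)}u|$ satisfies $m(D>s)=o(s^{-\alpha})$.
\item[(H4)] The initial condition has law $\Pb(d\omega,du)=m(d\omega)P_\omega(du)$, where $P_\omega$ is a finite measure on $[0,r(\omega)]$. Its mass $W(\omega)$ is at most $Cr(\omega)$ and is continuous on a set of full measure. For some $b_j\ge0$,
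\[
\Pb(r-u>s,\ j(\omega_0)=j)=(b_j+o(1))\,s^{1-\alpha}.
\]
\end{itemize}
The displacement is $X_t=x_\omega(u+t)-x_\omega(u)$. In equilibrium $u$ is uniform, $W=r/\bar r$ and $b_j=c_j/(\alpha-1)$.

Let $R=\max(1,\sup r)$, the supremum being taken with $\omega_0$ fixed, and let $R_k=R\circ G^k$. Then $R-r$ is bounded, and (H2) gives
\begin{equation}\label{tails}
m(R>s)\le Cs^{-\alpha},\qquad m(R;R>s)\le Cs^{1-\alpha}.
\end{equation}
For $s\ge2$, the function $H(s)=m(R^2;R\le s)$ is $O(s^{2-\alpha})$, $O(\ln s)$ or $O(1)$ according as $\alpha<2$, $\alpha=2$ or $\alpha>2$. In these three cases we put, respectively,
\[
a_t=t^{1/\alpha},\quad \sqrt{t\ln t},\quad \sqrt t,\qquad\text{and in each case}\quad
\ell_t=\max\{1,\ln(a_t^\alpha/t)\}.
\]

The transfer operator $\Lc$ of $m$ acts on \emph{one-sided} functions, that is, functions of $\omega_0,\omega_1,\dots$, and $\Lc1=1$. Let $\|\cdot\|$ be the supremum norm plus the Lipschitz constant for the distance $\theta^k$, where $k$ is the first index of disagreement and $\theta$ is close enough to $1$. We use three standard facts \cite{AD}.
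\begin{itemize}
\item[(F1)] $\|\Lc^k\phi-m(\phi)\|\le C\theta^k\|\phi\|$.
\item[(F2)] If $|g|\le\bar g(\omega_0)$, then $|\Lc g|\le Cm(\bar g)$. If $\bar g$ also bounds the Lipschitz constant of $g$ at fixed $\omega_0$, then $\|\Lc(g\phi)\|\le Cm(\bar g)\|\phi\|$.
\item[(F3)] If $A$ depends on the letters of index $\le i$, and $B$ on those of index $\ge i+k$ with $k\ge1$, then $|m(A\cap B)-m(A)m(B)|\le C\theta^km(A)m(B)$.
\end{itemize}
A sum of $f\circ G^i$ over an interval of indices, with $f$ regular, differs by a uniformly bounded amount from a function of the letters in that interval. So (F3) applies to events defined by such sums, after their thresholds are moved by a constant. Since $W\le CR_0$, upper bounds for such events with indices $\ge1$ pass from $m$ to $\Pb$.

Let $f$ be $\xi$ or $r-\bar r$. Sinai's lemma \cite{Bo} makes $f$ cohomologous, through a bounded function, to a one-sided regular function $f^+$. By (F1) and (F2), the series $\chi_1=\sum_{k\ge1}\Lc^kf^+$ converges in norm. Putting $d=f^++\chi_1-\chi_1\circ G$, we get
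\begin{equation}\label{mart}
f=d+\chi\circ G-\chi,\qquad \Lc d=0,\qquad |d|\le CR,
\end{equation}
with $\chi$ bounded and $d$ one-sided and regular.

For $\alpha\ge2$ we define the Gaussian width $\sigma_t$ as follows. If $\alpha>2$, then $\sigma_t^2=\sigma^2t$, where $\sigma^2=m(d^2)/\bar r$ for $f=\xi$. This is the Green--Kubo variance, and it is positive because $\xi$ is unbounded. If $\alpha=2$, then
\begin{equation}\label{sig}
\sigma_t^2=\frac t{\bar r}\,m(\xi^2;r\le\sqrt t)\sim\sigma^2t\ln t,\qquad \sigma^2=\sum_jc_jv_j^2 .
\end{equation}
The equivalence follows from (H2), since (H3) gives $m(D^2;r\le s)=o(\ln s)$. In both cases $\sigma_t\asymp a_t$.

Finally, we fix $n=\lceil t/r_{\min}\rceil+1$. Only the excursions $0,\dots,n$ can be visited by time $t$.

\section{Normal transport}

We first bound the fluctuations that are possible without a long excursion. For $f=\xi$ or $r-\bar r$, put
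\[
f_k^*=\max_{i\le k}\Big|\sum_{l<i}f\circ G^l\Big|,\qquad R_k^*=\max_{i<k}R_i .
\]

\begin{lemma}\label{L1}
(i) If $k\to\infty$ and $y/a_k\to\infty$, then $m(f_k^*>y)\to0$.

(ii) There are $M,\varepsilon_0>0$ such that, for large $k$ and $y\ge Ma_k\sqrt{\ell_k}$,
\[
m(f_k^*>y,\ R_k^*\le\varepsilon_0y)\le C(ky^{-\alpha})^{3/2},
\qquad m(f_k^*>y)\le Cky^{-\alpha}.
\]
\end{lemma}

\begin{proof}
For $0<h\le1/2$ and $\Lambda\ge1$, let $g=e^{hd}\one_{R\le\Lambda}$. Then
\[
g-1-hd\le C\min(h^2R^2,hR)+e^{Ch\Lambda}\one_{R>1/h}.
\]
By (\ref{tails}), (\ref{mart}) and (F2), $\Lc g\le1+\kappa$ with $\kappa=C[h^2H(1/h)+h^\alpha e^{Ch\Lambda}]$. Hence $(1+\kappa)^{i-k}\prod_{l=i}^{k-1}g\circ G^l$ is a nonnegative supermartingale as $i$ decreases from $k$ to $0$. We apply the maximal inequality to it and to its analogue for $-d$. A partial sum is the difference of two sums ending at $k-1$, so
\begin{equation}\label{exp}
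m(f_k^*>y,\ R_k^*\le\Lambda)\le C\exp(-hy/2+k\kappa).
\end{equation}
For (i), take $\Lambda=y$ and $h=A/y$ with $A\ge1$ fixed. Then $k\kappa\to0$ and $m(R_k^*>y)\to0$. Now let $A\to\infty$.

For (ii), put $L=\ln(y^\alpha/k)$, $h=4L/y$ and $\Lambda=\varepsilon_0y$, so that $hy/2=2L$. For small $\varepsilon_0$,
\[
kh^\alpha e^{Ch\Lambda}\le CL^\alpha e^{-L/2}\le C.
\]
If $\alpha<2$, then $kh^2H(1/h)\le Ckh^\alpha$ is bounded as well. If $\alpha\ge2$, then
\[
kh^2H(1/h)\le CL\cdot\frac{L\,k\,\bar H(y)}{y^2},
\]
where $\bar H(y)=\ln y$ for $\alpha=2$ and $\bar H=1$ for $\alpha>2$. The fraction decreases with $y$ in the stated range. At the lower end it is at most $C/M^2$ for large $k$. So $k\kappa\le L/2+C$ once $M$ is large, and (\ref{exp}) gives the first bound. Adding $m(R_k^*>\varepsilon_0y)$ gives the second.
\end{proof}

Below this threshold we need the exact Gaussian tail. Let $\Ph(y)$ be the probability that a standard normal variable exceeds $y$, and put $\hat x=\max(x,a_t)$.

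\begin{proposition}\label{P1}
Let $\alpha\ge2$ and $M\ge1$. For every sufficiently small fixed $\varepsilon>0$, uniformly in $0\le x\le Ma_t\sqrt{\ell_t}$,
\[
\Pb\Big(X_t>x,\ \max_{0\le k\le n}R_k\le\varepsilon\hat x\Big)
=(1+o(1))\,\Ph(x/\sigma_t)+o(t\hat x^{-\alpha}).
\]
\end{proposition}

\begin{proof}
Write $\ell=\ell_t$, $\Lambda=\varepsilon\hat x$ and $N=\lfloor t/\bar r\rfloor$. Let $S=\sum_{k=1}^Nd\circ G^k$, where $d$ corresponds to $\xi$.

\emph{Step 1: fixing the number of excursions.} Put $\Delta=t^{1/2-1/(8\alpha)}$. We discard three events.

The first is $R_0>\Delta$, which has probability $O(\Delta^{1-\alpha})$. The second is that a partial sum of $r-\bar r$ over $1,\dots,n$ exceeds $t^{3/4}$ in modulus. By Lemma~\ref{L1}(ii) its probability is $O(t^{1-3\alpha/4})$. Outside these two events, the excursion in progress at time $t$ has index within $Ct^{3/4}$ of $N$. The third event is that a sum of $\xi$ or of $r-\bar r$ over a subinterval of this window exceeds $\Delta$ in modulus. By the same lemma its probability is $O(t^{3/4}\Delta^{-\alpha})$.

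All three probabilities are $O(t^{1-\alpha/2-1/8})=o(t\hat x^{-\alpha})$. Outside these events, $X_t=S+O(\Delta)$ and $R_0\le\Lambda$. Since $\Delta\sqrt\ell/\sigma_t\to0$, a shift of $x$ by $O(\Delta)$ multiplies $\Ph(x/\sigma_t)$ by $1+o(1)$.

Let $W_l^-\le W\le W_l^+$ be the infimum and supremum of $W$ with $\omega_{-l},\dots,\omega_l$ fixed. By (H4) and dominated convergence, $m(W_l^\pm)\to1$. It therefore suffices to fix a large $l$, take $W_l=W_l^\pm$, and prove
\begin{equation}\label{goal}
\widetilde m(S>y\sigma_t)\sim m(W_l)\Ph(y),\qquad
d\widetilde m=W_l\prod_{k=1}^n\one_{R_k\le\Lambda}\,dm,
\end{equation}
uniformly for $-1\le y\le CM\sqrt\ell$.

\emph{Step 2: the generating function.} We use the weighted operator
\[
\Lc_\beta\phi=\Lc(g\phi),\qquad g=e^{\beta d}\one_{R\le\Lambda},\qquad \beta=z/\sigma_t,
\]
for $|\mathrm{Re}\,z|\le CM\sqrt\ell+1$ and $|\mathrm{Im}\,z|\le\ell$. For large $t$ we have $|\beta|\le h:=2\ell/\sigma_t$ and $h\Lambda\ge1$. On $\{R\le\Lambda\}$ we have $e^{|\mathrm{Re}\,\beta d|}\le K:=e^{CM^2\varepsilon\ell}$, where the constant in the exponent does not depend on $\varepsilon$.

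Call a quantity \emph{small} if it is $O(e^{-\delta\ell})$ for some $\delta>0$. With $\alpha'=\min(\alpha,5/2)$, both $1/a_t$ and $ta_t^{-\alpha'}$ are small. We choose $\varepsilon$ so that they remain small after multiplication by $K^2$.

Apply (F2) to $g-1$ and to $g-1-\beta d$, and use $\Lc d=0$. This gives
\[
\|\Lc_\beta-\Lc\|\le CKh,\qquad
\|\Lc_\beta1-1\|\le C\big(Kh^2H(\Lambda)+h\Lambda^{1-\alpha}\big)\le CK\ell^2/t .
\]
By (F1) and perturbation theory, $\Lc_\beta$ has a simple eigenvalue $\lambda_\beta$ near $1$, with a uniform spectral gap. Its projection $\Pi_\beta$ satisfies $\|\Pi_\beta-\Pi_0\|\le CKh$. Integrating the resolvent identity around $1$ gives
\[
\Pi_\beta1-1=\frac1{2\pi i}\oint(\zeta-\Lc_\beta)^{-1}(\Lc_\beta1-1)\,\frac{d\zeta}{\zeta-1}.
\]
So the eigenfunction $\phi_\beta$ with $m(\phi_\beta)=1$ obeys $\|\phi_\beta-1\|\le CK\ell^2/t$. From $\lambda_\beta=m(g)+m((g-1)(\phi_\beta-1))$ and Taylor's formula,
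\[
\lambda_\beta=1+\tfrac12\beta^2m(d^2;R\le\Lambda)
+O\big(h\Lambda^{1-\alpha}+Kh^3\Lambda^{3-\alpha'}+K^2h\ell^2/t\big).
\]
The error multiplied by $t$ is small. Moreover $N\,m(d^2;R\le\Lambda)/\sigma_t^2-1$ is small. Indeed it is $O(\Lambda^{2-\alpha}+1/t)$ for $\alpha>2$, and $O(\ln(\Lambda/\sqrt t)/\ln t)=O(\ell e^{-\ell})$ for $\alpha=2$. Hence $\lambda_\beta^N=e^{z^2/2}(1+\text{small})$.

The function $\psi=\Lc^{l+1}(W_l\circ G^l)$ has finite norm, because $W_l\le CR_0$ depends on finitely many letters. We have
\[
Q(z):=\int e^{zS/\sigma_t}d\widetilde m=\int\Lc_\beta^N\psi\prod_{k=0}^{n-N-1}\one_{R_k\le\Lambda}\,dm .
\]
The product equals $1$ outside a set of small measure $O(t\Lambda^{-\alpha})$. The nonleading part of $\Lc_\beta^N$ is exponentially small in $t$, whereas $|e^{z^2/2}|\ge e^{-\ell^2/2}$. Thus, uniformly in our rectangle,
\begin{equation}\label{Q}
Q(z)=m(W_l)\,e^{z^2/2}\,\big(1+O(e^{-\delta\ell})\big).
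\end{equation}

\emph{Step 3: inversion.} Let $y\ge0$. Under the probability $e^{yS/\sigma_t}d\widetilde m/Q(y)$, the variable $Z=S/\sigma_t-y$ has characteristic function
\[
e^{-i\tau y}Q(y+i\tau)/Q(y)=e^{-\tau^2/2}(1+\rho(\tau)).
\]
The function $\rho$ is analytic and vanishes at $0$. By (\ref{Q}) it is small for $|\mathrm{Re}\,\tau|\le\ell$, $|\mathrm{Im}\,\tau|\le1$. Hence $|\rho(\tau)|\le C|\tau|e^{-\delta\ell}$ for real $|\tau|\le\ell$. By Esseen's smoothing inequality, the distribution function of $Z$ is within $O(1/\ell)$ of the normal one. Therefore
\[
\widetilde m(S>y\sigma_t)=Q(y)e^{-y^2}\,\mathbb E\big[e^{-yZ};Z>0\big]
=Q(y)e^{-y^2}\big[e^{y^2/2}\Ph(y)+O(1/\ell)\big].
\]
Since $e^{y^2/2}\Ph(y)\ge1/(C\sqrt\ell)$, this proves (\ref{goal}) for $y\ge0$. The range $-1\le y<0$ follows from the same Esseen bound without tilting.
\end{proof}

For $\alpha=2$, the proof is unaffected if $\sigma_t^2$ is changed by $O(t)$.

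\section{Intermittent systems}

\subsection{One long excursion}

An excursion of type $j$ carries the particle beyond $x>0$ if it lasts longer than $x/v_j$ and starts before time $t-x/v_j$. It may also be in progress at time $0$. This suggests the function
\begin{equation}\label{J}
J(t,x)=\sum_{j:\,v_jt>x}\Big[c_j\Big(t-\frac x{v_j}\Big)+b_j\frac x{v_j}\Big]\Big(\frac{v_j}x\Big)^\alpha .
\end{equation}
It jumps at the ballistic fronts $x=v_jt$ when $b_j>0$. We fix $\eta>0$ and call $x$ \emph{admissible} if $0\le x\le Vt$ and $|x-v_jt|\ge\eta t$ for every $v_j>0$.

\begin{proposition}\label{P2}
Fix $0<\varepsilon\le1/(4V)$. If $x$ is admissible and $x/a_t\to\infty$, then
\[
\Pb\Big(X_t>x,\ \max_{0\le k\le n}R_k>\varepsilon x\Big)=J(t,x)+o(tx^{-\alpha}).
\]
\end{proposition}

\begin{proof}
Put $p=tx^{-\alpha}$, so that $p\to0$ and $x^{1-\alpha}\le Vp$. Let $E_k=\{R_k>\varepsilon x\}$. By (\ref{tails}) and (F3),
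\[
\sum_k\Pb(E_k)=O(p),\qquad \sum_{k<k'}\Pb(E_k\cap E_{k'})=O(p^2).
\]
So it suffices to evaluate $\sum_k\Pb(X_t>x,E_k)$.

Fix a small $\delta>0$. Let $B_k$ be the part of $E_k$ on which at least one of the following occurs:
\begin{itemize}
\item[(a)] a sum of $\xi$ or of $r-\bar r$, over an interval of indices contained in $[1,k-1]$ or in $[k+1,n]$, exceeds $\delta x$ in modulus;
\item[(b)] $k\ge1$ and $R_0>\delta x$;
\item[(c)] $D\circ G^k>\delta x$.
\end{itemize}
We claim that $\sum_k\Pb(B_k)=o(p)$. For (a), apply (F3) to the blocks $\{0\}$, $[1,k-1]$, $\{k\}$, $[k+1,n]$, and use Lemma~\ref{L1}(i). The contribution of (b) is $O(x^{1-\alpha}p)$. For (c) with $k\ge1$, distinguish $R_0\le A$ from $R_0>A$. The total is at most
\[
CAn\,m(D>\delta x)+CA^{1-\alpha}p .
\]
For $k=0$, splitting at $R_0=Ax$ gives $CAx\,m(D>\delta x)+C(Ax)^{1-\alpha}$. The claim follows from (H3) on letting $t\to\infty$ and then $A\to\infty$.

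On $E_k\setminus B_k$, with $k\ge1$, excursion $k$ starts at time $k\bar r+O(\delta x)$. All the other excursions together contribute $O(\delta x)$ to $X_t$. This includes an unfinished last excursion, whose duration is controlled by (a). Thus, for all $k\ge0$, we have $X_t=Y_k+O(\delta x)$ on $E_k\setminus B_k$, where
\[
Y_0=v_{j(\omega_0)}\min(r-u,t),\qquad
Y_k=v_{j(\omega_k)}\min\big(r\circ G^k,(t-k\bar r)_+\big).
\]
Also, $Y_k>x/2$ implies $E_k$. Up to $o(p)$, the sum we want therefore lies between the two values of $\sum_k\Pb(Y_k>x')$ at $x'=(1\pm C\delta)x$.

Put $s_j=x'/v_j$. By (H4),
\[
\Pb(Y_0>x')=\sum_{j:\,v_jt>x'}b_js_j^{1-\alpha}+o(p).
\]
To treat $k\ge1$, bound $W$ by $W_l^\pm$ as in the proof of Proposition~\ref{P1}, and use $R-C\le r\le R$. Then (F3) and (H2) give
\[
\Pb(r\circ G^k>s,\ j(\omega_k)=j)\sim\bar rc_js^{-\alpha}\qquad(k,s\to\infty).
\]
For $v_j>0$ there are $(t-s_j)_+/\bar r+O(1)$ indices with $k\bar r<t-s_j$. Any fixed number of them contributes $o(p)$. Hence $\sum_k\Pb(Y_k>x')=J(t,x')+o(p)$. By admissibility, $J(t,x')=J(t,x)+O(\delta p)$ for small $\delta$. Let $\delta\to0$.
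\end{proof}

\subsection{Transport}

We can now join the two regimes.

\begin{theorem}\label{T1}
Assume (H1)--(H4). If $\alpha\ge2$, then as $t\to\infty$, uniformly over admissible $x$,
\begin{equation}\label{main}
\Pb(X_t>x)=(1+o(1))\,\Ph(x/\sigma_t)+J(t,\hat x)+o(t\hat x^{-\alpha}).
\end{equation}
If $1<\alpha<2$, then $\Pb(X_t>x)=J(t,x)+o(tx^{-\alpha})$ for admissible $x$ with $x/t^{1/\alpha}\to\infty$. In all cases there is $M$ such that $\Pb(X_t>x)\le Ctx^{-\alpha}$ for large $t$ and every $x\ge Ma_t\sqrt{\ell_t}$.
\end{theorem}

If $v_{\max}=\max_jv_j>0$, then $J(t,x)\asymp tx^{-\alpha}$ for $0<x\le(v_{\max}-\eta)t$. In that range all errors in (\ref{main}) are therefore relative errors.

\begin{proof}
Choose $M$ large, and then $\varepsilon\le\min(\varepsilon_0/3,1/(4V))$ small enough for Proposition~\ref{P1}. Let $E=\{\max_{0\le k\le n}R_k>\varepsilon\hat x\}$.

Suppose first that $Ma_t\sqrt{\ell_t}\le x\le Vt$. Outside $E$, the first and last excursions contribute at most $x/2$ to $X_t$. Lemma~\ref{L1}(ii), with $y=x/3$, gives
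\[
\Pb(X_t>x,E^c)\le C(tx^{-\alpha})^{3/2}.
\]
Since $\Pb(E)\le Ctx^{-\alpha}$ and $|X_t|\le Vt$, the last assertion follows. Proposition~\ref{P2} then gives the asymptotics in this range. For $\alpha\ge2$ the Gaussian term is negligible here, because the estimate in the proof of Lemma~\ref{L1} shows that $x^2/(2\sigma_t^2)\ge2\ln(x^\alpha/t)$ for large $M$.

It remains to consider $\alpha\ge2$ and $x\le Ma_t\sqrt{\ell_t}$. Passing to subsequences, we may assume that $x/a_t$ either tends to infinity or stays bounded. In the first case we add Propositions~\ref{P1} and~\ref{P2}. In the second, $\Pb(E)$ and $J(t,\hat x)$ tend to zero while $\Ph(x/\sigma_t)$ is bounded below, so Proposition~\ref{P1} suffices.
\end{proof}

For the moments, let $g_q$ be the $q$th absolute moment of a standard normal variable, and put
\begin{align*}
I_q(t)&=q\sum_{j:\,v_j\ne0}|v_j|^\alpha\int_{a_t}^{|v_j|t}x^{q-1-\alpha}\Big[c_jt+(b_j-c_j)\frac x{|v_j|}\Big]dx,\\
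A_q&=\frac q{q+1-\alpha}\sum_j|v_j|^q\Big(\frac{c_j}{q-\alpha}+b_j\Big)\qquad(q>\alpha).
\end{align*}

\begin{theorem}\label{T2}
Assume (H1)--(H4). For $\alpha\ge2$, uniformly for $q$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{mom}
\langle|X_t|^q\rangle\sim g_q\sigma_t^q+I_q(t).
\end{equation}
For fixed $q$, the asymptotic behaviour of $\langle|X_t|^q\rangle$ is as follows, with $q_c=\max(\alpha,2\alpha-2)$:
\[
\begin{array}{c|c|c|c}
 & q<q_c & q=q_c & q>q_c\\ \hline
\alpha>2 & g_q\sigma^qt^{q/2} & (g_q\sigma^q+A_q)\,t^{\alpha-1} & A_qt^{q+1-\alpha}\\
\alpha=2 & g_q\sigma^q(t\ln t)^{q/2} & 2\sigma^2t\ln t & A_qt^{q-1}\\
1<\alpha<2 & \text{of order }t^{q/\alpha} & (\alpha-1)\sum_jc_j|v_j|^\alpha\,t\ln t & A_qt^{q+1-\alpha}
\end{array}
\]
For $\alpha=2$ and $q=2+s/\ln t$, with $s$ fixed,
\begin{equation}\label{window}
\frac{\langle|X_t|^q\rangle}{\sigma^2t\ln t}\longrightarrow e^{s/2}+2\,\frac{e^s-e^{s/2}}s ,
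\end{equation}
where the right side equals $2$ at $s=0$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{T1} to $X_t$ and to $-X_t$ in
\[
\langle|X_t|^q\rangle=q\int_0^{Vt}x^{q-1}\Pb(|X_t|>x)\,dx .
\]
Let $\alpha\ge2$. The Gaussian terms give $(1+o(1))g_q\sigma_t^q$. The terms $J$ give $I_q(t)$ from $x\ge a_t$, and $o(a_t^q)$ from $x<a_t$. Some $v_j$ is nonzero, so
\[
I_q(t)\asymp t\int_{a_t}^{Vt}x^{q-1-\alpha}dx .
\]
The error terms therefore contribute $o(a_t^q+I_q(t))$. By the last assertion of Theorem~\ref{T1}, the inadmissible $x$ contribute $O(\eta t^{q+1-\alpha})=O(\eta I_q(t))$. Letting $\eta\to0$ proves (\ref{mom}).

Let $\alpha<2$ and $q\ge\alpha$. The range $x\le Aa_t$ contributes at most $(Aa_t)^q=o(I_q(t))$. The same argument, followed by $A\to\infty$, gives $\langle|X_t|^q\rangle\sim I_q(t)$. For $q<\alpha$, the upper bound comes from $\Pb(|X_t|>x)\le Ctx^{-\alpha}$. The lower bound comes from Theorem~\ref{T1} at $x=Aa_t$, with $A$ large and fixed.

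Finally we integrate. For $q>\alpha$ we find $I_q(t)\sim A_qt^{q+1-\alpha}$. For $q<\alpha$ we have $I_q(t)=O(ta_t^{q-\alpha})$, and
\[
I_\alpha(t)\sim\alpha\sum_jc_j|v_j|^\alpha\,t\ln(t/a_t).
\]
This gives the table. In (\ref{window}), the first term comes from $\sigma_t^q$ and the second from $I_q(t)\sim2\sigma^2t\int_{a_t}^tx^{q-3}dx$.
\end{proof}

Equation (\ref{window}) describes the rounding of the phase transition at finite times. We now verify (H1)--(H4) in the three examples. Paths of maps are interpolated linearly between integer times.

\subsection{Intermittent diffusion I}

Let $\hat f$ be a map of $[0,1]$ with three increasing full branches $\mathsf L,\mathsf C,\mathsf R$, satisfying $\hat f(1-x)=1-\hat f(x)$. Away from $0$ and $1$, each closed branch is $C^2$ with slope greater than $1$. At the origin we assume
\[
\hat f(0)=0,\qquad \hat f'(0)=1,\qquad \hat f''(x)\sim A\gamma(\gamma-1)x^{\gamma-2},\qquad 1<\gamma<2 .
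\]
We lift the map to the line with jumping numbers $-1,0,1$, and take initial points uniformly in one cell.

As letters we use the words $\mathsf C$, $\mathsf L^i\mathsf C$, $\mathsf L^i\mathsf R$, $\mathsf R^i\mathsf C$, $\mathsf R^i\mathsf L$ ($i\ge1$) of \cite{AC}, with $r$ the length of the word. The map $\hat f^r$ has full branches and is uniformly expanding. Its distortion is uniformly H\"older, by the estimate for passages near a neutral point in \cite[Section 6]{Y99}. It is therefore Gibbs--Markov, with a positive continuous invariant density $\varrho$ on $[0,1]$.

The displacement $\xi$ is an integer fixed by $\omega_0$, plus the change of the fractional part. So it is regular, and it has mean zero by symmetry. Words starting with $\mathsf L$ get velocity $-1$ and the others get $+1$; then $D$ is bounded. The words starting with $\mathsf L^k$ fill an interval $(0,x_k)$, where $x_k\sim(A(\gamma-1)k)^{-1/(\gamma-1)}$. Hence (H1)--(H3) hold with
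\[
\alpha=\frac1{\gamma-1},\qquad c_\pm=\frac{\varrho(0)}{\bar r}\Big(\frac\alpha A\Big)^\alpha .
\]
The uniform ensemble has $u=0$ and $W=1/\varrho$, so (H4) holds with $b_\pm=0$. Theorems~\ref{T1} and~\ref{T2} apply to the nonlinear map, with
\[
A_q=\frac{2c_+\,q}{(q-\alpha)(q+1-\alpha)} .
\]

\subsection{Intermittent diffusion II}

The second example is the odd map of $[-1,1]$ introduced by Pikovsky \cite{Pi}. For $\gamma>1$ it is defined by
\[
x=\begin{cases}
(1+\hat f(x))^\gamma/(2\gamma), & 0<x<1/(2\gamma),\\
\hat f(x)+(1-\hat f(x))^\gamma/(2\gamma), & 1/(2\gamma)<x<1 .
\end{cases}
\]
It preserves normalized Lebesgue measure, which we take as the initial law. The displacement is $X_t=\sum_{i<t}\hat f^i(x)$. Distortion bounds for this map appear in \cite{CHMV}; we give a short direct argument.

We induce on $Y=(0,1/(2\gamma))$. For $y\in Y$, put
\[
z_0=1-y,\qquad z_{i+1}=z_i-\frac{z_i^\gamma}{2\gamma},\qquad h_k(y)=\frac{z_k^\gamma}{2\gamma}.
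\]
The intervals $h_k(Y)$, $k\ge0$, tile $Y$. The point $h_k(y)$ first enters $-Y$ at $-y$, after $k+1$ steps. So the first return map to $Y$ has inverse branches $h_k\circ h_l$, with $r=k+l+2$, and Kac's formula gives $\bar r=4\gamma$. With $\alpha=\gamma/(\gamma-1)$, the recursion gives $z_i\sim(2\alpha/i)^{\alpha-1}$, uniformly in $y$.

Differentiating in $y$ and using Bernoulli's inequality,
\[
\frac{z_{i+1}'}{z_i'}=1-\frac{z_i^{\gamma-1}}2\le\Big(\frac{z_{i+1}}{z_i}\Big)^\gamma ,
\]
so $|z_i'|\le Cz_i^\gamma$. Since $|h_k'|=\frac12z_k^{\gamma-1}\prod_{i<k}(1-\frac12z_i^{\gamma-1})$, we obtain
\[
|h_k'|\le\tfrac12,\qquad
\big|(\ln|h_k'|)'\big|\le Cz_k^{\gamma-1}+C\sum_iz_i^{2\gamma-2}\le C .
\]
The return map is thus Gibbs--Markov. The bound $\sum_i|z_i'|\le C$ shows that $\xi$ is regular, and $m(\xi)=0$ because $x$ has mean zero.

Give the letter $(k,l)$ velocity $-1$ if $k\ge l$, and $+1$ otherwise. Each of $k$ and $l$ exceeds $s$ with probability asymptotic to $(2\alpha/s)^\alpha$. By bounded distortion, both do so with probability $O(s^{-2\alpha})$. Since $\sum_{i\le k}z_i=o(k)$, we have $D\le C(1+\min(k,l))+o(r)$. Hence (H1)--(H4) hold for every $\gamma>1$, with
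\[
c_\pm=\frac{(2\alpha)^\alpha}{4\gamma},\qquad b_\pm=\frac{c_\pm}{\alpha-1},\qquad
A_q=\frac{(2\alpha)^{\alpha-1}\,q(q-1)}{(q-\alpha)(q+1-\alpha)} .
\]
The exponent called $\alpha$ in \cite{AC} for this map is our $\alpha-1$. At $\gamma=2$, for example, $\langle X_t^2\rangle\sim8t\ln t$ and $\langle X_t^4\rangle\sim8t^3$.

\subsection{The Lorentz gas with infinite horizon}

Consider a $\mathbb Z^2$-periodic array of disjoint convex scatterers in the plane, with $C^3$ boundaries of positive curvature. The particle has unit speed, and the free area per cell is $|Q|$. Its initial law has a continuous density $\rho(\mathbf x,\mathbf v)$ with respect to the normalized Liouville measure.

A \emph{corridor} is a maximal open strip free of scatterers. We assume that one exists; modulo translations there are finitely many. Let $\mathbf e_j$ be their directions, each taken with both signs, and let $L_j$ be the length of the primitive lattice vector along $\mathbf e_j$. Writing $w_{\mathcal C}$ for the width of a corridor $\mathcal C$ on the torus, define
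\begin{equation}\label{cb}
c_j=\frac{L_j}{2\pi|Q|}\sum_{\mathcal C\parallel\mathbf e_j}w_{\mathcal C}^2,\qquad
b_j=\frac1{2\pi|Q|}\sum_{\mathcal C\parallel\mathbf e_j}w_{\mathcal C}\int_{\mathcal C}\rho(\mathbf x,\mathbf e_j)\,d\mathbf x .
\end{equation}
In equilibrium $\rho=1$ and $b_j=c_j$. Fix a unit vector $\mathbf e$ that is not orthogonal to all corridors. Let $X_t$ be the component of the displacement $\mathbf X_t$ along $\mathbf e$, and put $v_j=\mathbf e\cdot\mathbf e_j$.

Let $F$ be the collision map, $\mu$ its invariant probability, $\tau$ the flight time and $\bar\tau=\mu(\tau)$. We use three published results.
\begin{itemize}
\item[(B1)] Every sufficiently long flight crosses one corridor, and lies inside it except for a bounded length. Also $\mu(\tau>s)=O(s^{-2})$ \cite{Bl,SV}.
\item[(B2)] $F$ is modelled by a Young tower with exponential tails \cite{Y98,Ch}. In symbolic form, $\omega$ codes an orbit, and the letter $\omega_0$ fixes the sequence of scatterers hit in its first $\mathcal N(\omega_0)$ flights. The variable $\mathcal N$ has exponential tails, and the tower over $m$ projects onto $\mu$. By uniform hyperbolicity, if $\omega$ and $\omega'$ agree for $|i|\le k$, their $l$th collisions are at distance at most $C\theta^k(\theta^l+\theta^{\mathcal N-l})$, for $0\le l\le\mathcal N$.
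\item[(B3)] Let $\kappa$ be the change of cell in one flight. There is $c_0>0$ such that, for each $A$ and all $1\le i\le A\ln k$,
\[
\mu\big(k\le|\kappa|<k+1,\ |\kappa|\circ F^i\ge c_0k^{4/5}\big)\le C_Ak^{-3-2/45}.
\]
This is \cite[Lemma 16]{SV}, in the form used in \cite[Section 3]{MPT}.
\end{itemize}
By (B2), $r$ and $\xi$ are regular, and $\bar r=m(\mathcal N)\bar\tau$. Time reversal gives $m(\xi)=0$, so (H1) holds with $V=1$. The measure $P_\omega(du)$ is $\rho\,du/\bar r$, with $\rho$ evaluated along the orbit. Its mass is continuous and at most $Cr$.

\emph{Single flights.} Assign to each flight the index $j$ of the nearest corridor direction, and let $\tau^+$ be the time to the next collision. From any point of $\mathcal C$, the directions near $\mathbf e_j$ that stay in $\mathcal C$ for time $s$ fill an angle $w_{\mathcal C}/s+O(s^{-3})$. By (B1), starting points outside the corridor, and the bounded time between exit and collision, contribute $O(s^{-2})$. Therefore
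\begin{equation}\label{first}
\Pb(\tau^+>s,\ j)=b_j/s+o(1/s).
\end{equation}
For $\rho=1$ the same computation reads
\[
\bar\tau^{-1}\mu\big((\tau-s)_+;\,j\big)=c_j/s+O(s^{-2}).
\]
The monotone density theorem, and integration in $s$, give respectively
\begin{equation}\label{flight}
\mu(\tau>s,\ j)\sim\bar\tau c_js^{-2},\qquad
\mu(\tau^2;\tau\le s,\ j)=2\bar\tau c_j\ln s+O(1).
\end{equation}

\emph{Excursions.} Let $\tau^*$ be the longest flight of an excursion, and let $r'=r-\tau^*$. Note that $\tau-|\kappa|$ is bounded. Sum (B3) over $i$ and over $k$ up to a small multiple of $s^{5/4}$, and use (B1) for longer flights. This gives
\[
\mu\big(\tau>s,\ \tau\circ F^i>s\text{ for some }1\le i\le A\ln s\big)=O(s^{-2-1/45}).
\]
For large $A$ we have $m(\mathcal N>A\ln s)=O(s^{-3})$. If $\mathcal N\le A\ln s$ and $r'>s$, then two flights of the excursion exceed $s/(A\ln s)$. Consequently
\begin{equation}\label{rest}
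m(r'>s)=O(s^{-2-1/50}).
\end{equation}

Define the type of a letter as the index of the longest flight on one reference orbit with that letter. By (B2), the type agrees with the index of the actual longest flight unless $r\le2r'+C$. By (B1), a long flight of index $j$ stays within bounded distance of uniform motion along $\mathbf e_j$. Hence $D\le C(1+r')$, and (\ref{rest}) gives (H3) with $\alpha=2$.

The mean number of flights per excursion that exceed $s$ and have index $j$ is $m(\mathcal N)\mu(\tau>s,j)\sim\bar rc_js^{-2}$. Flights other than the longest contribute at most $m(r'/s;r'>s)=o(s^{-2})$. Since $r=\tau^*+r'$, another use of (\ref{rest}) gives (H2).

For (H4), H\"older's inequality and (\ref{rest}) show that
\[
m(r';r>s)+m(r;r'>\delta s)=o(1/s)\qquad\text{for each }\delta>0 .
\]
So, up to probability $o(1/s)$, a particle with $r-u>s$ starts in the longest flight and has $\tau^+\le r-u\le\tau^++\delta s$. Now (H4) follows from (\ref{first}) on letting $\delta\to0$.

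Finally, $\xi^2$ differs by $O(r(1+r'))$ from the sum of $v_j^2\tau^2$ over the flights of the excursion. This error is integrable, by H\"older's inequality and (\ref{rest}). Replacing the cutoff $r\le s$ by $\tau\le s$ in that sum costs at most $s\,m(r;r>s)=O(1)$. By (\ref{flight}),
\[
m(\xi^2;r\le s)=2\bar r\sigma^2\ln s+O(1),
\]
so $\sigma_t^2=\sigma^2t\ln t+O(t)$. We have reached the following result.

\begin{theorem}\label{T3}
For the planar Lorentz gas with infinite horizon, Theorems~\ref{T1} and~\ref{T2} hold with $\alpha=2$, the constants (\ref{cb}), $\sigma^2=\sum_jc_jv_j^2$ and $\sigma_t=\sigma\sqrt{t\ln t}$. In equilibrium, uniformly over admissible $x\le(v_{\max}-\eta)t$,
\begin{equation}\label{lor}
\Pb(X_t>x)\sim\Ph\Big(\frac x{\sigma\sqrt{t\ln t}}\Big)+\frac t{\hat x^2}\sum_{j:\,v_jt>x}c_jv_j^2 .
\end{equation}
Let $c=\sum_jc_j$ and $b=\sum_jb_j$, and let $\mathbf Z$ be a centred Gaussian vector with covariance $\sum_jc_j\,\mathbf e_j\otimes\mathbf e_j$. For every continuous initial density,
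\[
\langle|\mathbf X_t|^q\rangle\sim
\begin{cases}
\langle|\mathbf Z|^q\rangle\,(t\ln t)^{q/2}, & 0<q<2,\\[2pt]
2c\,t\ln t, & q=2,\\[2pt]
\dfrac q{q-1}\Big(\dfrac c{q-2}+b\Big)t^{q-1}, & q>2 .
\end{cases}
\]
\end{theorem}

\begin{proof}
Only the Euclidean moments remain to be treated. For any vector $\mathbf X$, the quantity $|\mathbf X|^q$ is a constant multiple of the average of $|\mathbf e\cdot\mathbf X|^q$ over unit vectors $\mathbf e$. Theorem~\ref{T2} applies to all but at most two of these vectors. Its estimates for two independent directions dominate those for every other direction, so we may pass to the limit under the average.
\end{proof}

Equating the two terms of (\ref{lor}) places the crossover from the Gaussian to the power law at
\[
x\sim\sigma\sqrt{2t\ln t\,\ln\ln t}.
\]
For a square lattice of discs of radius $r_0\in[1/\sqrt8,1/2)$, only the horizontal and vertical corridors are open, and
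\[
c=\frac{2(1-2r_0)^2}{\pi(1-\pi r_0^2)} .
\]

\section{Conclusions}

For $\alpha\ge2$, the tail of the displacement is the sum of a Gaussian term and the contribution of one long excursion. The corner of $\nu(q)$ marks the order at which the second takes over the moments. For the Lorentz gas the two contribute equally at $q=2$, which proves the doubling. Above the corner the amplitudes remember the initial ensemble through the numbers $b_j$, while at and below it they do not, except at the corner itself when $\alpha>2$.

The results do not resolve the shape of the ballistic fronts, and they give no convergence rates. For $q<\alpha<2$ we have obtained only the order of the moments; their convergence in equilibrium is treated in \cite{GM}. The case $\alpha\le1$, where the mean excursion time is infinite, is outside our assumptions.

\end{document}
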